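# The optimal trade-off between colors and locality for bipartite graphs in online-LOCAL

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akbari et al. showed that bipartite graphs can be 3-colored with locality $O(\log n)$ in the online-LOCAL model, and asked how the locality depends on the number of colors. We answer this up to an absolute constant factor. For every $4\le c\le n$, the optimal locality $T$ satisfies $T+1=\Theta(2^{\log^* n-\log^* c})$. In particular, a fourth color lowers the locality from $\Theta(\log n)$ to $\Theta(2^{\log^* n})$. The algorithm is deterministic, and the lower bound also holds for randomized algorithms. We also show that, for each fixed $k$, every graph $G$ can be colored with $(2k+2)\chi(G)$ colors with locality $O(\log^{(k)} n)$.

## 1. Introduction

In the **online-LOCAL** model [1], an adversary chooses an $n$-vertex graph $G$ and requests its vertices in some order $v_1,\dots,v_n$. At time $r$, an algorithm with locality $T$ sees the subgraph $G_r$ induced by the vertices within distance $T$ of $v_1,\dots,v_r$. It must then color $v_r$ irrevocably. The algorithm knows $n$ and has unlimited memory and computation.

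Let $T(n,c)$ be the least locality of a deterministic algorithm that properly $c$-colors every $n$-vertex bipartite graph.

Logarithms are binary, $\log^{(k)}$ is the $k$-fold logarithm, and $[n]=\{1,\dots,n\}$. Put $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$. Let $\log^*x$ be the least $j\ge0$ with $x\le\exp_j(1)$.

### Previous results

- Akbari, Eslami, Lievonen, Melnyk, Särkijärvi and Suomela [1, Theorem 1.1] proved $T(n,3)=O(\log n)$. They also observed that $T(n,2)=\Theta(n)$.
- Chang, Mishra, Nguyen, Yang and Yeh [2] proved $T(n,3)=\Omega(\log n)$. This was extended to randomized algorithms in [3]. Recent work [4] treats the three-color problem in the dynamic-LOCAL model.
- With locality $0$, bipartite graphs need $\Theta(\log n)$ colors [5, 6].
- For $\chi$-colorable graphs with fixed $\chi\ge3$, using $2\chi-2$ colors requires locality $\Omega(n)$ [2]. For general $c$, the LOCAL algorithm of [7] gives locality $\tilde O(n^{1/\lfloor (c-1)/(\chi-1)\rfloor})$. Determining the online-LOCAL complexity is posed as an open problem in [2].

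Question 5 of [1] asks for the trade-off between colors and locality. To my knowledge, for fixed $c\ge4$ the best upper bound on $T(n,c)$ was still $O(\log n)$, and no superconstant lower bound was known. For $\chi\ge3$ and a constant number of colors, the known upper bounds for general graphs were polynomial.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for all $4\le c\le n$,
$$2^{\log^*n-\log^*c-4}\ \le\ T(n,c)+1\ \le\ C\cdot 2^{\log^*n-\log^*c}.$$
With $-6$ in place of $-4$, the lower bound also holds for randomized algorithms that succeed with probability at least $1/2$ against an oblivious adversary.

Together with the known cases $c=2,3$, this settles the trade-off for bipartite graphs. The function $2^{\log^*n}$ grows more slowly than $\log^{(k)}n$ for every fixed $k$.

**Theorem 2.** Let $k,q\ge1$ be integers with $n\le\exp_k(q)$. A deterministic online-LOCAL algorithm with locality $O(k^22^kq)$ colors every $n$-vertex graph $G$ with at most $(2k+2)\chi(G)$ colors.

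Thus locality $O(\log n)$ suffices for $4\chi$ colors, locality $O(\log\log n)$ suffices for $6\chi$ colors, and so on.

Theorem 1 also answers Question 4 of [1] negatively. That question asks whether randomized LOCAL, online-LOCAL and two intermediate models are equivalent for locally checkable problems on unrooted trees. Four-coloring trees of maximum degree 4 needs $\Omega(\log\log n)$ rounds in randomized LOCAL [8, 9]. By Theorem 1, its deterministic online-LOCAL locality is $O(2^{\log^*n})$.

### Method and credit

At every time step, the algorithm computes a tentative coloring of the visible graph. A requested vertex then chooses a distribution on a few past times, so that adjacent vertices choose nearly the same distribution (Section 3). This gives Theorem 2. For bipartite graphs, equivariant maps between spheres combine the tentative colors at these times into one of four colors (Sections 4 and 5). The lower bound shows that one more exponential in the size of the graph lets the adversary defeat twice the locality (Section 6).

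The dyadic recursion in Section 3 adapts an idea from differentially private interior-point algorithms [10, 11]. The function $2^{\log^*}$ also governs private quasi-concave optimization [12]. Dimension-lowering equivariant maps for cyclic groups go back to Stolz and Meyer (see Crabb [13]); we need maps with controlled Lipschitz constants and construct them here. Merging pieces that received the same colors is the classical idea behind online coloring lower bounds [5].

Beyond standard facts about degrees of maps, the proofs of Theorems 1 and 2 use two external results, both stated in Section 4.

## 2. Records

Two nondecreasing sequences $a,a'$ of length $t$ **interlace** if $a_i\le a'_{i+1}$ and $a'_i\le a_{i+1}$ for all $1\le i<t$.

A **$t$-record** is a pair $(a,\sigma)$, where $a_1\le\dots\le a_t$ are positive integers and $\sigma$ maps the integer interval $[a_1,a_t]$ to $\{\pm1\}$. Two records **conflict** if their sequences interlace and their sign functions are opposite at every point where both are defined.

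**Lemma 3.** Suppose the $t$-records with entries in $[n]$ can be $c$-colored so that conflicting records get different colors. Then $T(n,c)\le t-1$.

*Proof.* Use locality $t-1$. At each time $r$, compute any proper coloring $\phi_r:V(G_r)\to\{\pm1\}$.

Let $a_i(v)$ be the first time at which a vertex within distance $t-i$ of $v$ is requested. Thus $v$ becomes visible at time $a_1(v)$ and is requested at time $a_t(v)$. At the latter time the algorithm knows the record $(a(v),\ r\mapsto\phi_r(v))$, and it outputs the color of this record.

Let $uv$ be an edge. A vertex within distance $t-i-1$ of $v$ is within distance $t-i$ of $u$. Hence $a_i(u)\le a_{i+1}(v)$, and symmetrically. Also $\phi_r(u)=-\phi_r(v)$ whenever both are defined. So the two records conflict. ∎

There are finitely many such records, so a suitable coloring can be found by exhaustive search once it is known to exist.

## 3. Choosing a time stably

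For a probability distribution $\mu$ on $[m]$, let $H(\mu)$ be the smallest integer interval containing its support. Write
$$\|\mu-\nu\|_K=\max_x|\mu([x])-\nu([x])|,\qquad \operatorname{cl}(y)=\min(1,\max(0,y)).$$

The next lemma reduces the choice of a point of $[2^\ell]$ to the choice of a point of $[\ell]$.

**Lemma 4.** Let $\ell\ge1$ and $0<\varepsilon\le1/16$. To each distribution $\mu$ on $[2^\ell]$ one can assign a distribution $\mu'$ on $[\ell]$ and a map $S_\mu:H(\mu')\times[0,1)\to H(\mu)$ with the following properties, where $\delta=\|\mu-\nu\|_K$.

1. Two points, depending only on $\mu$, cut $[0,1)$ into intervals on which every $S_\mu(i,\cdot)$ is constant.
2. $\|\mu'-\nu'\|_K\le2\delta/(1-4\varepsilon)$.
3. For all $\theta$ outside a set of measure at most $6\delta/\varepsilon$, we have $S_\mu(i,\theta)=S_\nu(i,\theta)$ for every $i\in H(\mu')\cap H(\nu')$.

*Proof.* For $0\le i\le\ell$, split $[2^\ell]$ into $2^i$ equal intervals, called the blocks of depth $i$. Let $x$ be the least point with $\mu([x])\ge1/2$. This point lies in the support of $\mu$.

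Let $B_i$ be the block of depth $i$ containing $x$. Let $L_i$ and $R_i$ be the masses strictly to its left and right, and put $w_i=2\max(L_i,R_i)$. All three sequences are nondecreasing, with $w_0=0$ and $w_\ell\le1$.

Every other block of depth $i$ has mass at least $1/2$ on one side. So $w_i$ is the minimum, over all blocks of depth $i$, of twice the larger side mass. Each side mass changes by at most $\delta$ when $\mu$ is replaced by $\nu$. Therefore
$$|w_i(\mu)-w_i(\nu)|\le2\delta,\qquad\text{and}\qquad w_i(\mu)+2\delta<1\ \Longrightarrow\ B_i(\mu)=B_i(\nu).\tag{1}$$

**Construction.** Define $\mu'$ by
$$\mu'([i])=\operatorname{cl}\Big(\frac{w_i-\varepsilon}{1-4\varepsilon}\Big)\quad(1\le i<\ell),\qquad\mu'([\ell])=1.$$
Property 2 follows from (1).

Let $h$ be the largest index with $w_h<1-2\varepsilon$. If $h=\ell$, put $P=x$. Otherwise let $P$ be the first point of the right half of $B_h$. In that case $w_{h+1}>w_h$, so both halves of $B_h$ have positive mass. In either case $P\in H(\mu)$, and $P$ is determined by $B_h$.

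Put
$$g=\min_{0\le j\le\ell}|w_j-(1-2\varepsilon)|,\qquad s=\operatorname{cl}\Big(\frac{2g}{\varepsilon}-1\Big),\qquad \lambda=\frac2\varepsilon\max_{0\le j\le\ell}\min\Big(L_j,\frac\varepsilon2-R_j\Big).$$
Then $s,\lambda\in[0,1]$. Define
$$S_\mu(i,\theta)=\begin{cases}P&\text{if }\theta<s,\\ \min B_i&\text{if }s\le\theta<\lambda,\\ \max B_i&\text{if }\theta\ge\max(s,\lambda).\end{cases}$$
Property 1 is immediate.

**The values lie in $H(\mu)$.** The last two cases occur only if $s<1$. Then $g<\varepsilon$, so some $i^*\ge1$ has $1-3\varepsilon<w_{i^*}<1-\varepsilon$. This gives $\mu'([i^*])=1$.

Let $i\in H(\mu')$. Then $i\le i^*$ and
$$\varepsilon<w_i<1-\varepsilon.\tag{2}$$
The lower bound follows from $\mu'([i])>0$ if $i<\ell$, and from $i=i^*$ if $i=\ell$.

By (2), $L_i+R_i>\varepsilon/2$. In the maximum defining $\lambda$, term $i$ therefore equals $\varepsilon/2-R_i$, which is less than $L_i$. Later terms are at most term $i$, and earlier terms are at most $L_i$. Hence the maximum is attained at some $j\le i$, and
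$$\varepsilon/2-R_i\ \le\ \lambda\varepsilon/2\ \le\ L_i.$$

If $\theta<\lambda$, then $\lambda>0$ and so $L_i>0$. Since $B_i$ contains $x$, this gives $\min B_i\in H(\mu)$. If $\theta\ge\lambda$, then $\lambda<1$ and so $R_i>0$. This gives $\max B_i\in H(\mu)$.

**Property 3.** We may assume that $\delta<\varepsilon/6$ and $H(\mu')\cap H(\nu')\ne\emptyset$. Discard the values of $\theta$ between $s(\mu)$ and $s(\nu)$. By (1), they have measure at most $4\delta/\varepsilon$.

Suppose $\theta$ is below both thresholds. Then $g(\mu)>\varepsilon/2>2\delta$. By (1), the two distributions have the same $h$ and the same $B_h$, hence the same $P$.

Suppose $\theta$ is at least both thresholds, and let $i\in H(\mu')\cap H(\nu')$. By (1) and (2), the blocks $B_0,\dots,B_i$ are the same for $\mu$ and $\nu$. Both maxima defining $\lambda$ are attained among these blocks, so $|\lambda(\mu)-\lambda(\nu)|\le2\delta/\varepsilon$. After we discard the values of $\theta$ between $\lambda(\mu)$ and $\lambda(\nu)$, both maps choose the same endpoint of $B_i$. ∎

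### Iterating the lemma

Fix $k,q,t\ge1$ with $n\le\exp_k(q)$, and put
$$\gamma=2^k/t.$$
Let $v$ be a vertex or record with sequence $a_1\le\dots\le a_t$ in $[n]$. Let $\mu_v^k$ be the distribution of a uniformly random entry of this sequence, viewed as a distribution on $[\exp_k(q)]$. Then $H(\mu_v^k)=[a_1,a_t]$.

For $j=k,\dots,1$, apply Lemma 4 with $\varepsilon_j=1/(16j^2)$ and set $\mu_v^{j-1}=(\mu_v^j)'$. Thus $\mu_v^j$ is a distribution on $[\exp_j(q)]$.

Suppose the sequences of $u$ and $v$ interlace. For every $x$, their numbers of entries in $[x]$ differ by at most one, so $\|\mu_u^k-\mu_v^k\|_K\le1/t$. Since $\prod_j(1-4\varepsilon_j)\ge1-\sum_j1/(4j^2)>1/2$, we obtain
$$\|\mu_u^j-\mu_v^j\|_K\le2\gamma\,2^{-j}\qquad(0\le j\le k).\tag{3}$$

For $0\le\alpha<\beta\le k$, compose the maps $S_{\mu_v^j}(\cdot,\theta)$ for $j=\alpha+1,\dots,\beta$, **using the same $\theta$ throughout**. This gives a map
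$$X_v^{\alpha,\beta}:H(\mu_v^\alpha)\times[0,1)\to H(\mu_v^\beta).$$

**Lemma 5.** There is an absolute constant $C_1$ such that:

1. At most $2(\beta-\alpha)$ points cut $[0,1)$ into intervals on which every $X_v^{\alpha,\beta}(i,\cdot)$ is constant.
2. Suppose the sequences of $u$ and $v$ interlace. For all $\theta$ outside a set of measure at most $C_1\gamma2^{-\alpha/2}$, we have $X_u^{\alpha,\beta}(i,\theta)=X_v^{\alpha,\beta}(i,\theta)$ for every $i\in H(\mu_u^\alpha)\cap H(\mu_v^\alpha)$.

*Proof.* Take the union of the cut points, and the union of the exceptional sets, from Lemma 4. Outside the exceptional sets, equality passes from each level to the next, because a common value lies in both domains. By (3), the exceptional sets have total measure at most
$$192\gamma\sum_{j>\alpha}j^22^{-j}\le C_1\gamma2^{-\alpha/2}.\qquad∎$$

### Proof of Theorem 2

Use locality $t-1$ and the sequences $a(v)$ from the proof of Lemma 3. Now let $\phi_r$ be a proper coloring of $G_r$ with colors $1,\dots,\chi(G_r)$.

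Let $\bar\mu_v$ be the mean of $\mu_v^0$. For $\theta\in[0,1)$ we have $\lfloor\bar\mu_v+\theta\rfloor\in H(\mu_v^0)$. Let $p_v$ be the distribution of
$$X_v^{0,k}(\lfloor\bar\mu_v+\theta\rfloor,\theta)$$
for uniform $\theta$. Rounding adds one cut point, so $p_v$ is supported on at most $D=2k+2$ times in $[a_1(v),a_t(v)]$.

For an edge $uv$, (3) gives $|\bar\mu_u-\bar\mu_v|\le2q\gamma$. Hence $\|p_u-p_v\|_1\le(4q+2C_1)\gamma$. Choose $t=O(k^22^kq)$ so that this is less than $D^{-2}$.

Sort the weights of $p_v$ in decreasing order, padding with zeros. The first is at least $1/D$, and weight number $D+1$ is zero. So for some $d_v\in[D]$, weights number $d_v$ and $d_v+1$ differ by at least $D^{-2}$. Let $A_v$ be the set of the $d_v$ heaviest times. Give $v$ the color
$$\big(d_v,\ \phi_{\min A_v}(v)\big).$$

Suppose $uv$ is an edge with $d_u=d_v$. For $x\in A_u$ and $y\notin A_u$,
$$p_v(x)-p_v(y)\ge D^{-2}-\|p_u-p_v\|_1>0.$$
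Thus $A_u=A_v$. The second coordinates then come from the same proper coloring, so they differ. ∎

## 4. Equivariant maps with small Lipschitz constants

Let $\zeta_m=\exp(2\pi\mathbf i/m)$. We regard $S^{2d-1}$ as the unit sphere in $\mathbb C^d$. We identify $\mathbb C^2$ with the quaternions by $(z_1,z_2)\mapsto z_1+z_2\mathbf j$. Then $S^3$ is a group, and complex scalars act on it by left multiplication.

Call $f$ an **$(M,m)$-map** if $f(\zeta_Mz)=\zeta_mf(z)$ for all $z$.

We use two published results.

**Fact A** (Serre [14]). The group $\pi_d(S^3)$ is finite for every $d\ge4$.

**Fact B** (Chambers, Dotterrer, Manin and Weinberger [15, Theorem B], with target $S^3$). For $L\ge1$, any two homotopic $L$-Lipschitz maps $S^d\to S^3$ are joined by an $O_d(L)$-Lipschitz homotopy $S^d\times[0,1]\to S^3$.

By Fact B, a null-homotopic $L$-Lipschitz map $S^d\to S^3$ has an $O_d(L)$-Lipschitz extension to the unit ball: place the homotopy on a collar and use a constant map inside. The same holds for maps on the boundary of a cylinder, since a cylinder is bi-Lipschitz equivalent to a ball.

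**Lemma 6.** For every $d\ge2$ there is a positive integer $K_d$ with the following property. For every $m\ge2$, there is a null-homotopic $(K_dm^2,m)$-map $S^{2d-1}\to S^3$ with Lipschitz constant $m^{O_d(1)}$.

*Proof.* For an integer $b\ge1$, let $P_b:\mathbb C^d\to\mathbb C^d$ multiply the argument of every coordinate by $b$ while keeping its absolute value. This map preserves norms, is $b$-Lipschitz, and has degree $b^d$ on the unit sphere. It is a $(bM,M)$-map for every $M$.

**Base case $d=2$.** Put $M=m^2$. Then $P_m:S^3\to S^3$ is an $(M,m)$-map of degree $M$.

Take a spherical cap of radius $1/M$. Its $M$ translates under the powers of $\zeta_M$ are disjoint. Map the cap to $S^3$ with degree $-1$ and Lipschitz constant $O(M)$, sending its boundary to $1$. Copy this map to all the translates, and use the value $1$ elsewhere. The result is an $O(M)$-Lipschitz map $\psi$ of degree $-M$ with $\psi(\zeta_Mz)=\psi(z)$.

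The quaternion product $f(z)=P_m(z)\psi(z)$ is an $O(M)$-Lipschitz $(M,m)$-map. Degrees add under pointwise multiplication in $S^3$. So $f$ has degree zero and is null-homotopic.

**Inductive step.** Let $f$ be the map for $d$, with $M=K_dm^2$. Let $B$ be the closed unit ball of $\mathbb C^d$. By Fact B, $f$ has an extension $E:B\to S^3$ with Lipschitz constant $m^{O_d(1)}$. The map $E'(z)=\zeta_mE(\zeta_M^{-1}z)$ also extends $f$.

Define $W:\partial(B\times[0,1])\to S^3$ to be $E$ on the bottom, $E'$ on the top, and $f$ on the side. Put $b=|\pi_{2d}(S^3)|$, which is finite by Fact A.

The map $P_b\times\mathrm{id}$ has degree $b^d$ on the $2d$-sphere $\partial(B\times[0,1])$. Precomposing with it multiplies the homotopy class of $W$ by $b^d$. So $W\circ(P_b\times\mathrm{id})$ is null-homotopic. By Fact B, it has an $m^{O_d(1)}$-Lipschitz extension $Q:B\times[0,1]\to S^3$.

Put $\xi=\zeta_{bM}$. Then
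$$Q(z,1)=\zeta_mE(\zeta_M^{-1}P_bz)=\zeta_mQ(\xi^{-1}z,0).$$
So $Q$ extends to $B\times\mathbb R$, with the same Lipschitz constant, by the rule
$$Q(\xi z,s+1)=\zeta_mQ(z,s).\tag{4}$$
This extension has period $bM$ in $s$, because $m$ divides $M$. For $|z|=1$ it equals $f(P_bz)$, independently of $s$.

For $(z,w)\in S^{2d+1}\subset\mathbb C^d\times\mathbb C$, write $w=|w|\exp(2\pi\mathbf i s/(bM))$ and define
$$F(z,w)=Q\Big(\frac{z}{\max(|z|,1/2)},\ s\Big).$$
Where $|z|>1/2$, this does not depend on $s$. In particular it is well defined at $w=0$. Where $|z|<3/4$, we have $|w|>1/2$, so $s$ is locally an $O(bM)$-Lipschitz function of $w$. These two regions cover the sphere, so $F$ is $m^{O_d(1)}$-Lipschitz. By (4), it is a $(bM,m)$-map.

Finally, put $b'=|\pi_{2d+1}(S^3)|$. Then $F\circ P_{b'}$ is a null-homotopic $(b'bM,m)$-map. Take $K_{d+1}=b'bK_d$. ∎

Lemma 6 gives no control on how the constants depend on $d$. We get such control by iterating it in one fixed dimension.

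**Lemma 7.** There is an absolute constant $C_2$ such that, for all $D\ge1$ and $m\ge2$, there are $M\ge2$, $L\ge1$ and an $L$-Lipschitz $(M,m)$-map from the unit sphere of $\mathbb C^{2D}$ to $S^3$, with
$$\log M,\ \log L\ \le\ C_2D^{1/8}\log m.$$

*Proof.* Use Lemma 6 with $d=512$, and put $K=K_{512}$. Extend its maps by $z\mapsto|z|f(z/|z|)$. This increases a Lipschitz constant $L$ to at most $1+2L$. So for every $m\ge2$ we have a norm-preserving $(Km^2,m)$-map $\mathbb C^{512}\to\mathbb C^2$ with Lipschitz constant at most $m^A$, where $A$ is absolute.

Set $M_0=m$ and $M_{j+1}=KM_j^2$, so that $KM_j=(Km)^{2^j}$. Applying the map for $M_j$ to each block of 512 coordinates gives a norm-preserving, $M_j^A$-Lipschitz $(M_{j+1},M_j)$-map
$$\mathbb C^{2\cdot256^{j+1}}\to\mathbb C^{2\cdot256^j}.$$

Let $r\ge1$ be least with $256^r\ge D$. Then $2^r\le2D^{1/8}$. Pad the input with zeros and compose these maps for $j=r-1,\dots,0$. This gives $M=M_r\le(Km)^{2^r}$ and $L\le(Km)^{A2^r}$. ∎

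We also need to turn a sparse distribution of points of $S^3$ into a single unit vector.

**Lemma 8.** Fix $D\ge1$. Consider pairs $(p,z)$, where $p$ is a distribution on at most $D$ integers and $z$ maps its support to $S^3$. One can assign to each pair a unit vector $J(p,z)\in\mathbb C^{2D}$ such that:

1. $J(p,\zeta z)=\zeta J(p,z)$ for every unit complex number $\zeta$.
2. If $\eta\ge0$ and $|z-z'|\le\eta$ on the common support of $p$ and $p'$, then
$$|J(p,z)-J(p',z')|\le2D^2\big(\eta+2\|p-p'\|_1\big).$$

*Proof.* Let $A_\tau=\{x:p(x)>\tau\}$, and let $e_1,\dots,e_D$ be the standard basis of $\mathbb C^D$. Put
$$V(p,z)=\int_0^1e_{|A_\tau|}\otimes z(\min A_\tau)\,d\tau,$$
where the integrand is zero if $A_\tau$ is empty.

The sets $A_\tau$ are nested, so those of equal size coincide. Hence the $j$-th block of $V$ has norm equal to the measure of $\{\tau:|A_\tau|=j\}$. These $D$ norms sum to $\max p\ge1/D$, so $|V|\ge D^{-2}$.

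The sets $A_\tau$ for $p$ and $p'$ differ only on a set of $\tau$ of measure at most $\|p-p'\|_1$. Therefore $|V(p,z)-V(p',z')|\le\eta+2\|p-p'\|_1$.

Take $J=V/|V|$, and use $\big|V/|V|-V'/|V'|\big|\le2|V-V'|/|V|$. ∎

## 5. The upper bound in Theorem 1

Put
$$q=\lfloor c/4\rfloor,\qquad k=\log^*n-\log^*c+4.$$
Since $\exp_3(q)\ge4q+3\ge c$, we have $\log^*\exp_k(q)>\log^*n$. So $\exp_k(q)>n$, and Section 3 applies.

We will color the $t$-records with $4q$ colors whenever $\gamma=2^k/t$ is below a positive absolute constant. By Lemma 3, this proves the upper bound.

We process the $k$ levels in stages of rapidly growing length. This lets the factor $2^{-\alpha/2}$ in Lemma 5 pay for the Lipschitz constants in Lemma 7.

### Constants

Nothing in this subsection depends on $n$, $c$ or $t$. Put
$$b_0=0,\qquad b_g=2^{2^g}\ \ (g\ge1),\qquad D_g=2b_{g+1}+1,\qquad m_0=4.$$
For $g=0,1,\dots$, apply Lemma 7 to $D_g$ and $m_g$. This gives an integer $m_{g+1}$ and an $L_g$-Lipschitz $(m_{g+1},m_g)$-map $\Psi_g$. Put $\Lambda_g=2D_g^2L_g$.

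For an absolute constant $C_3\ge1$,
$$\log m_{g+1},\ \log\Lambda_g\ \le\ C_3\,b_{g+1}^{1/8}\log m_g.$$
By induction, both quantities are at most $2C_3^{g+1}(b_1\cdots b_{g+1})^{1/8}$. For $g\ge1$ we have $b_1\cdots b_{g+1}\le b_g^4$. Hence
$$\log(\Lambda_0\cdots\Lambda_g)\le2(g+1)C_3^{g+1}\sqrt{b_g}=o(b_g).$$
Consequently
$$C_4=\sum_{g\ge0}\Lambda_0\cdots\Lambda_g\,2^{-b_g/2}\tag{5}$$
is a finite absolute constant.

### From records to points of $S^3$

For a record $v=(a,\sigma)$, define an integer function $h_v$ on $[a_1,a_t]$. Choose $h_v(a_1)\in\{0,1\}$ with $(-1)^{h_v(a_1)}=\sigma(a_1)$. Moving to the right, increase $h_v$ by one at each sign change of $\sigma$, and leave it unchanged otherwise. Then $(-1)^{h_v}=\sigma$.

If $u$ and $v$ conflict, their signs are opposite on the common interval and so change at the same places there. Thus on that interval
$$h_u-h_v=\Delta\quad\text{for a single odd integer }\Delta.\tag{6}$$
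If the interval is empty, take $\Delta=1$.

Let $N$ be least with $b_N\ge k$. Put $k_g=\min(b_g,k)$ and $H_v^g=H(\mu_v^{k_g})$. We define maps $z_v^g:H_v^g\to S^3$ for $g=N,\dots,0$. Start with
$$z_v^N(x)=\big(\zeta_{m_N}^{\,h_v(x)},\,0\big).$$
For $g<N$ and $i\in H_v^g$, let $p_{v,i}^g$ be the distribution of $X_v^{k_g,k_{g+1}}(i,\theta)$ for uniform $\theta$. By Lemma 5, it is supported on at most $D_g$ points of $H_v^{g+1}$. Using Lemma 8 with $D=D_g$, set
$$z_v^g(i)=\Psi_g\big(J(p_{v,i}^g,\ z_v^{g+1})\big).$$

Fix conflicting records $u,v$, with $\Delta$ as in (6). Put
$$\eta_g=\max_{i\in H_u^g\cap H_v^g}\big|z_u^g(i)-\zeta_{m_g}^{\Delta}z_v^g(i)\big|,$$
where an empty maximum is zero. By (6), $\eta_N=0$.

Let $g<N$, so that $k_g=b_g$, and let $i\in H_u^g\cap H_v^g$. Equivariance gives
$$\zeta_{m_g}^\Delta z_v^g(i)=\Psi_g\big(J(p_{v,i}^g,\ \zeta_{m_{g+1}}^\Delta z_v^{g+1})\big).$$
Lemma 5 gives $\|p_{u,i}^g-p_{v,i}^g\|_1\le2C_1\gamma2^{-b_g/2}$. So by Lemma 8,
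$$\eta_g\le\Lambda_g\big(\eta_{g+1}+4C_1\gamma2^{-b_g/2}\big).$$
Unrolling this recurrence and using (5) yields $\eta_0\le4C_1C_4\gamma$. Choose $t=\lceil16C_1C_42^k\rceil$. Then
$$\eta_0\le1/4.\tag{7}$$

### From $S^3$ to four colors

The Hopf map $\pi(z)=\bar z\,\mathbf j\,z$ sends $S^3$ to the sphere $S^2$ of imaginary unit quaternions. It is 2-Lipschitz. Since $\bar{\mathbf i}\,\mathbf j\,\mathbf i=-\mathbf j$, it satisfies $\pi(\mathbf iz)=-\pi(z)$.

Let $y_1,\dots,y_4\in S^2$ be the vertices of a regular tetrahedron. Its inradius is $1/3$, so every $y\in S^2$ has $\langle y,y_l\rangle\ge1/3$ for some $l$.

For a record $v$, put $\kappa_v=\min H_v^0\in[q]$ and $Y_v=\pi(z_v^0(\kappa_v))$. Choose $l_v\in[4]$ with $\langle Y_v,y_{l_v}\rangle\ge1/3$. Give $v$ the color $(\kappa_v,l_v)$.

Suppose conflicting records $u,v$ get the same color. We have $\kappa_u=\kappa_v$, $\zeta_{m_0}=\mathbf i$, and $\Delta$ is odd. So (7) gives $|Y_u+Y_v|\le2\eta_0\le1/2$. But $l_u=l_v$ gives $|Y_u+Y_v|\ge2/3$, a contradiction.

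We used $4q\le c$ colors and $t=O(2^k)$. This proves the upper bound. ∎

## 6. The lower bound in Theorem 1

Fix $c\ge4$. We use two games between Builder and Painter. In both, Painter has $c$ colors.

### The record game $\mathcal R(t,R)$

In round $r=1,\dots,R$, Builder presents a $t$-record whose last entry is $r$, and Painter colors it. Builder wins if two conflicting records get the same color.

Builder wins $\mathcal R(1,c+1)$, because 1-records with different entries always conflict.

### The forest game $\mathcal F(t,R)$

In step $y=1,2,\dots$, Builder adds a node named $y$ to a rooted forest. The node is one of the following:

- a leaf, which has level 1;
- the parent of two existing roots $y^+,y^-$ of the same level $r<R$, in which case it has level $r+1$.

Write $x\preceq y$ if $x$ is $y$ or a descendant of $y$. Let $I(y)$ be the integer interval $[\min\{x:x\preceq y\},\,y]$. Builder must ensure that $I(y^+)\cap I(y^-)=\emptyset$.

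The edge from $y$ to $y^\pm$ has sign $\pm1$. For comparable nodes $x,x'$, let $\operatorname{sgn}(x,x')$ be the product of the signs on the path between them. For three pairwise comparable nodes,
$$\operatorname{sgn}(x,x')\operatorname{sgn}(x',x'')=\operatorname{sgn}(x,x'').$$

The forest defines a graph $\Gamma$. Its vertices are the triples $(x,a,s)$, where $x$ is a node, $a\in[R]^t$ is nondecreasing with $a_1=\operatorname{level}(x)$, and $s\in\{\pm1\}$. Vertices $(x,a,s)$ and $(x',a',s')$ are adjacent when
$$x,x'\text{ are comparable},\qquad a,a'\text{ interlace},\qquad ss'=-\operatorname{sgn}(x,x').$$
The graph $\Gamma$ is bipartite, because $s\cdot\operatorname{sgn}(x,\text{root of }x)$ is a proper 2-coloring. Later steps never change adjacency between existing vertices.

After creating $y$, Builder requests one vertex $(x,a,s)$ with $x\preceq y$ and $a_t=\operatorname{level}(y)$. Painter colors it. No vertex is requested twice, since $y$ is the unique ancestor of $x$ at level $a_t$. Builder wins if two adjacent vertices get the same color.

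**Lemma 9.** If Builder wins $\mathcal R(t,R)$, then Builder wins $\mathcal F(t,R)$ within $c^{R^2}$ steps.

*Proof.* Fix a winning strategy for $\mathcal R(t,R)$. For $h\in[c]^{r-1}$, let $\rho(h)$ be the record it presents in round $r$ after Painter's answers $h$.

We define a procedure $\mathrm{Build}(r)$, which returns a new root of level $r$ together with a *history* in $[c]^r$.

1. If $r=1$, create a leaf $y$ and let $h$ be empty. Otherwise, call $\mathrm{Build}(r-1)$ repeatedly until two of the returned roots have the same history $h$. Create their parent $y$.
2. Let $\rho(h)=(a,\sigma)$. Descend from $y$ to a node $x$ of level $a_1$, moving from level $j+1$ to level $j$ along the edge of sign $\sigma(j)\sigma(j+1)$.
3. Request $(x,a,\sigma(a_1))$. The history of $y$ is $h$ followed by Painter's answer.

The two children come from separate calls, so their intervals are disjoint. Step 1 makes at most $c^{r-1}+1$ calls. If $N_r$ is the largest possible number of steps of $\mathrm{Build}(r)$, then $N_1=1$ and
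$$N_r\le(c^{r-1}+1)N_{r-1}+1\le c^rN_{r-1}.$$
So $N_R\le c^{R^2}$.

Let $\mathrm{Build}(R)$ return $y_R$ with history $h$. Since the fixed strategy wins, there are rounds $r\ne r'$ with $h_r=h_{r'}$ whose records $(a,\sigma)$ and $(a',\sigma')$ conflict. Choose $\omega:[R]\to\{\pm1\}$ extending both $\sigma$ and $-\sigma'$.

For $j=R-1,\dots,1$, let $y_j$ be the child of $y_{j+1}$ along the edge of sign $\omega(j)\omega(j+1)$. Each $y_j$ has history $(h_1,\dots,h_j)$, and $\operatorname{sgn}(y_i,y_j)=\omega(i)\omega(j)$.

The vertices requested at steps $y_r$ and $y_{r'}$ are therefore
$$(y_{a_1},a,\omega(a_1))\qquad\text{and}\qquad(y_{a'_1},a',-\omega(a'_1)).$$
They are adjacent, and both have color $h_r$. ∎

The next lemma doubles the length of the records.

**Lemma 10.** If Builder wins $\mathcal F(t,R)$ within $N$ steps, then Builder wins $\mathcal R(2t,N)$.

*Proof.* For each node $y$, define $\omega_y:I(y)\to\{\pm1\}$ recursively. For a leaf it is $+1$. For any other node it equals $\omega_{y^+}$ on $I(y^+)$, equals $-\omega_{y^-}$ on $I(y^-)$, and is $+1$ elsewhere. This is well defined because the two intervals are disjoint. By induction,
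$$\omega_y=\operatorname{sgn}(x,y)\,\omega_x\quad\text{on }I(x),\qquad\text{whenever }x\preceq y.\tag{8}$$

Builder simulates the forest strategy. Suppose it requests $(x,a,s)$ in step $y$. Let $x_i$ be the ancestor of $x$ at level $a_i$, so that $x=x_1\preceq\dots\preceq x_t=y$. In round $y$ of the record game, Builder presents the sequence
$$\big(\min I(x_t),\dots,\min I(x_1),\ x_1,\dots,x_t\big)$$
with the sign function $s\operatorname{sgn}(x,y)\,\omega_y$ on $I(y)$. This is a $2t$-record with last entry $y$. Painter's answer is passed to the forest strategy.

It remains to show that adjacent requests give conflicting records. Let $(x,a,s)$ and $(x',a',s')$ be adjacent and requested in steps $y$ and $y'$. All the nodes $x_i,x'_i$ lie on the path from the lower of $x,x'$ to its root. Since $a$ and $a'$ interlace,
$$I(x_i)\subseteq I(x'_{i+1})\quad\text{and}\quad I(x'_i)\subseteq I(x_{i+1})\qquad(1\le i<t).$$
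These inclusions give all the interlacing inequalities for the new sequences except the two in the middle. Those are $\min I(x_1)\le x'_1$ and $\min I(x'_1)\le x_1$. They hold because $I(x_1)$ and $I(x'_1)$ are nested.

For the signs, assume $y\preceq y'$. The common domain is $I(y)$. There, by (8) and $s'=-s\operatorname{sgn}(x,x')$,
$$s'\operatorname{sgn}(x',y')\,\omega_{y'}=-s\operatorname{sgn}(x,x')\operatorname{sgn}(x',y')\operatorname{sgn}(y',y)\,\omega_y=-s\operatorname{sgn}(x,y)\,\omega_y.$$
So the records conflict. ∎

**Lemma 11.** If Builder wins $\mathcal F(t,R)$ within $N$ steps, then $T(n,c)\ge t$ for all $n\ge2NR^t$.

*Proof.* Suppose some algorithm has locality $t-1$. Embed $[N]\times[R]^t\times\{\pm1\}$ in $[n]$, and regard unused names as isolated vertices. At every step, this makes $\Gamma$ an $n$-vertex bipartite graph.

Consider the vertex requested in step $y$. We claim that, at this or any later step, every vertex $(x,a,s)$ at distance $d\le t-1$ from it satisfies
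$$x\preceq y\qquad\text{and}\qquad a_{t-d}\le\operatorname{level}(y).$$
This holds for $d=0$. Suppose it holds for $(x,a,s)$ with $d<t-1$, and let $(x',a',s')$ be a neighbor. Interlacing gives
$$\operatorname{level}(x')=a'_1\le a'_{t-d-1}\le a_{t-d}\le\operatorname{level}(y).$$
Since $x'$ is comparable with $x\preceq y$, it follows that $x'\preceq y$. This proves the claim.

Thus later steps do not change what the algorithm has already seen. Painter can therefore answer each request by running the algorithm on the current graph. These answers are exactly the algorithm's outputs on the final graph with the same sequence of requests. They form a proper partial coloring, contradicting Builder's win. ∎

### Completing the proof

Put $R_0=c+1$ and $R_{j+1}=c^{R_j^2}$. By Lemmas 9 and 10 and induction, Builder wins $\mathcal R(2^j,R_j)$, and wins $\mathcal F(2^j,R_j)$ within $R_{j+1}$ steps.

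We have $R_0^4\le\exp_2(c)$. Since $4\log c\le R_j^2$, we also have $R_{j+1}^4\le2^{R_j^4}$. Hence $R_j^4\le\exp_{j+2}(c)$ for all $j$.

Moreover $2^j\le R_j$, so $R_j^{2^j}\le2^{R_j^2}\le R_{j+1}$. Therefore
$$2R_{j+1}R_j^{2^j}\le R_{j+1}^4\le\exp_{j+3}(c).$$
Lemma 11 now gives
$$T(n,c)\ge2^j\qquad\text{whenever }n\ge\exp_{j+3}(c).\tag{9}$$

Take $j=\log^*n-\log^*c-4$. If $j<0$, the claimed bound is trivial. Otherwise $\log^*\exp_{j+3}(c)<\log^*n$, so (9) applies. This proves the deterministic lower bound.

**Randomized algorithms.** Take $j=\log^*n-\log^*c-6$, which we may assume is nonnegative. Put $n_0=\exp_{j+3}(c)$ and $K=2^{n_0^2}$. Then $n\ge\exp_2(n_0)\ge Kn_0$.

There are at most $K$ instances consisting of a bipartite graph on $[n_0]$ and a request order. Present $K$ independent, uniformly random such instances one after another, on disjoint vertex sets. Pad with isolated vertices to reach $n$ vertices.

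Consider an algorithm with locality less than $2^j$. Condition on its random bits and on all earlier instances. Its behavior on the next instance is then a deterministic algorithm for $n_0$-vertex graphs. By (9), it fails on that instance with probability at least $1/K$.

Its overall success probability is thus at most $(1-1/K)^K<1/2$. By averaging, the same bound holds for some fixed graph and order. This completes the proof of Theorem 1. ∎

## 7. Remaining questions

The lower-bound graphs have unbounded degree. Theorem 1 therefore does not determine the locality on graphs of fixed maximum degree at least $c$. For graphs of chromatic number at least 3, it remains open whether a fixed number of colors can beat every iterated logarithm in Theorem 2.
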